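\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{SELF-ENERGY AND BINDING OF HOLES IN THE REPULSIVE HUBBARD MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Holes in the half-filled Hubbard model on the square and cubic lattices are
studied for large repulsion $U$, with bounds that are uniform in the volume.
The energy of one hole, and with it the Mott gap, is determined through the
first term that vanishes as $U\to\infty$. This term is of order $U^{-1/2}$ in
two dimensions and $U^{-2/5}$ in three, and it equals the energy of a
ferromagnetic bubble. Two holes can share one bubble, and we prove that they
bind, although the only force in the model is repulsive. For any number of
holes the excitation energy is bounded below by a constant times that number.
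\end{abstract}

\section{Introduction}

The Hubbard model is the simplest description of electrons that move through
a crystal and repel each other. With one electron per site and strong
repulsion it is expected to be an insulating antiferromagnet. Much of the
interest in the model comes from the hope that the holes made by removing
electrons from this insulator attract each other.

Two elementary questions come before any theory of the doped material. What
does one hole cost? Do two holes cost less than twice as much? In one
dimension the energies are known from the solution of Lieb and Wu \cite{LW}.
In higher dimensions the rigorous results on the ground state are mostly of a
different kind; see \cite{L,T} for reviews. Nagaoka's theorem \cite{N} says
that a single hole makes the whole lattice ferromagnetic if the repulsion is
infinite. At finite repulsion this is no guide to a large system, since the
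ferromagnet loses exchange energy in proportion to its volume. Rigorous strong
coupling expansions \cite{DFF} have errors that are also proportional to the
volume, and the energy of one hole is lost in them.

There is an old conjecture for the answer. The hole should polarize a ball
around itself, the `Nagaoka polaron', whose radius balances kinetic against
exchange energy. Several holes should then prefer a common ferromagnetic
region \cite{V,EKL,EBHA}. The evidence is variational and numerical; see
\cite{WA} for one hole in the closely related $t$--$J$ model. Simulations of
that model on small lattices, on the other hand, have found binding only when
the exchange constant exceeds a threshold \cite{BM}. Trial states cannot
decide the matter, because a proof of binding needs a \emph{lower} bound on
the energy of one hole that is accurate to a few per cent of the energy of the
bubble. We know of no such bound in the literature, and we supply one here.

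The idea comes from the work of Lieb and Loss \cite{LL} on the self-energy of
an electron in the quantized radiation field. There the particle lowers its
kinetic energy by putting the field into an expensive state in a region of
optimal size, which produces exponents unknown to perturbation theory. Further
particles can use the same region, and this can cause binding. For lower bounds
Lieb and Loss keep only the field energy near the particle and play it off
against the kinetic energy, in one case by a Poincar\'e inequality on small
cells. (For the sharp constant in their problem see \cite{BH,F}.) In our
problem the spins take the place of the field.

We now fix the notation and state the results. The unit of energy is the
hopping amplitude. Let $d=2$ or $3$, and let $\Lambda=(\mathbb Z/L\mathbb Z)^d$
with $L\geq4$ even. With the usual fermion operators $c_{x\sigma}$, put
\[
q_x=1-\sum_\sigma c^*_{x\sigma}c_{x\sigma}\ ,\qquad
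v_{xy}=-\sum_\sigma c^*_{x\sigma}c_{y\sigma}\ .
\]
Thus $q_x=1,0,-1$ at an empty, singly occupied and doubly occupied site. For
$Y\subset\Lambda$ let
\begin{equation}
H_Y=T_Y+\frac U2D_Y\ ,\qquad
T_Y=\sum_{\langle xy\rangle\subset Y}(v_{xy}+v_{yx})\ ,\qquad
D_Y=\sum_{x\in Y}q_x^2\ ,
\end{equation}
where $\langle xy\rangle$ runs over nearest neighbor bonds. This is the
standard Hamiltonian, with interaction $U\sum n_{x\uparrow}n_{x\downarrow}$,
plus $UQ/2$, where $Q=\sum_{x\in Y}q_x$ is the conserved net number of holes.

Let $E(Y)$ be the lowest eigenvalue of $H_Y$, and $E_n(Y)$ the lowest one with
$Q=n$. We write $E_n=E_n(\Lambda)$. The particle-hole transformation
$c_{x\sigma}\to(-1)^xc^*_{x\sigma}$ shows that $E_{-n}(Y)=E_n(Y)$. The
{\bf Mott gap} and the {\bf pair binding energy} are
\begin{equation}
\Delta=E_1+E_{-1}-2E_0\ ,\qquad \Delta_{\rm pair}=2E_1-E_2-E_0\ .
\end{equation}
Two holes are said to bind if $\Delta_{\rm pair}$ stays above a positive
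number as $L\to\infty$.

One constant from the Heisenberg antiferromagnet enters. Let
$s_{xy}=\frac14-S_x\cdot S_y$ be the projection of two spins onto their
singlet, and let $X_Y=\sum_{\langle xy\rangle\subset Y}s_{xy}$. Since
$0\leq s_{xy}\leq1$, the usual decomposition of a large cube into small ones
gives a number $a$ such that
\begin{equation}
a\ell^d-d\ell^{d-1}\ \leq\ \|X_K\|\ \leq\ a\ell^d
\label{eq:a}
\end{equation}
for every cube $K\subset\mathbb Z^d$ with $\ell^d$ sites. The N\'eel state
shows that $a\geq d/2$. Set
\begin{equation}
J=\frac4U\ ,\quad R=(aJ)^{-1/(d+2)}\ ,\quad
\varepsilon=R^{-2}=aJR^d\ ,\quad \mu_0=\frac U2-2d\ .
\end{equation}
Note that $J\ll\varepsilon\ll1$ for large $U$. If
$\lambda_1(\Omega_r)\leq\lambda_2(\Omega_r)\leq\dots$ are the Dirichlet
eigenvalues of the ball $\Omega_r\subset\mathbb R^d$ of radius $r$, define
\begin{equation}
\kappa_n=\min_{r>0}\Bigl[\ \sum_{j=1}^n\lambda_j(\Omega_r)+|\Omega_r|\ \Bigr]\ .
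\label{eq:kappa}
\end{equation}
Then $\kappa_1=2\sqrt\pi\,j_{0,1}\approx8.52$ for $d=2$, where $j_{0,1}$ is the
first zero of the Bessel function $J_0$, and
$\kappa_1=\frac53\pi^2(2/\pi)^{2/5}\approx13.73$ for $d=3$.

Below, $C$ denotes constants that depend only on $d$. The symbol $o(1)$ denotes
a quantity that tends to zero when $U\to\infty$ and $L/R\to\infty$. No other
relation between $L$ and $U$ is assumed. In particular, $L$ may be sent to
infinity first.

\begin{theorem}
The energy of one hole satisfies
\begin{equation}
E_1-E_0=\mu_0+(\kappa_1+o(1))\,\varepsilon\ .
\end{equation}
Hence the Mott gap is
\begin{equation}
\Delta=U-4d+(2\kappa_1+o(1))\,(4a/U)^{2/(d+2)}\ .
\end{equation}
\label{theo:one}
\end{theorem}

An expansion in powers of $1/U$ cannot produce the last term. In one
dimension, where a hole cannot rearrange the spins, the correction to $U-4$ is
indeed of order $1/U$ \cite{LW}.

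\begin{theorem}
For each fixed $n\geq1$,
\begin{equation}
E_n-E_0\leq n\mu_0+(\kappa_n+o(1))\,\varepsilon\ .
\label{eq:upper}
\end{equation}
Two holes bind: there are constants $U_0$ and $M_0$ such that
\begin{equation}
\Delta_{\rm pair}\ \geq\
\begin{cases}
(4a/U)^{1/2} & \text{if } d=2\ ,\\
0.6\,(4a/U)^{2/5} & \text{if } d=3\ ,
\end{cases}
\label{eq:pair}
\end{equation}
for all $U\geq U_0$ and all $L\geq M_0R$.
\label{theo:pair}
\end{theorem}

The binding energy is thus much larger than the exchange constant $J$. The last
theorem concerns any number of holes, including a positive density of them.

\begin{theorem}
If $U$ is large enough then, for all $L$, all $Y\subset\Lambda$ and all $n$,
\begin{equation}
E_n(Y)\geq E(Y)+|n|\,(\mu_0-CJ)\ .
\end{equation}
In particular, every ground state of $H_Y$ has $Q=0$.
\label{theo:many}
\end{theorem}

The system stays half filled as long as the chemical potential for holes is
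below $\mu_c=\min_{n\geq1}(E_n-E_0)/n$. Theorems \ref{theo:pair} and
\ref{theo:many} give
\begin{equation}
\mu_0-CJ\ \leq\ \mu_c\ \leq\ \mu_0+(\kappa_\infty+o(1))\,\varepsilon\ ,
\label{eq:muc}
\end{equation}
where $\kappa_\infty=\lim\kappa_n/n$. By Weyl's law
$\kappa_\infty=2\sqrt{2\pi}\approx5.01$ for $d=2$, and
$\kappa_\infty\approx7.38$ for $d=3$. Since $\kappa_\infty<\kappa_1$, doping
begins strictly inside the one-particle gap. The phase separation proposed in
\cite{V,EKL} would have this effect. We do not prove phase separation, however,
and we do not prove that (\ref{eq:upper}) is sharp for $n\geq2$. Our value of
$U_0$ is not explicit, so nothing is claimed about moderate $U$, or about
superconductivity.

One difficulty has no counterpart in \cite{LL}. The half-filled ground state
already has a positive density of empty sites, so it is not clear where `the'
hole is. In Section \ref{sec:many} we identify it as a world line that crosses
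the whole interval of imaginary time. The sum over everything outside such a
line is modeled on the backbone expansion for the Ising model \cite{A}. The
Faber--Krahn inequality enters in Section \ref{sec:one} as it does in the
theory of the Wiener sausage \cite{DV}.

\section{ENERGY OF THE BACKGROUND}

We first show that the energy of a piece of the lattice can be separated from
that of the rest. The operator $v_{xy}+v_{yx}$ has norm 2 and interchanges the
two eigenspaces of the projection $q_x^2$. By Schwarz's inequality,
\begin{equation}
\pm(v_{xy}+v_{yx})\leq\theta Uq_x^2+J/\theta\qquad\text{for all }\theta>0\ .
\label{eq:bond}
\end{equation}
Let $\partial Y$ be the set of sites outside $Y$ that have a neighbor in $Y$.

\begin{lemma}
If $Y\subset Z\subset\Lambda$, then
\begin{eqnarray}
E(Z)&\leq&E(Y)+E(Z\setminus Y)\ \leq\ E(Z\setminus Y)\ ,\label{eq:sub}\\
H_Z&\geq&H_Y+E(Z\setminus Y)-CJ|\partial Y|\ .\label{eq:cut}
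\end{eqnarray}
\label{lem:cut}
\end{lemma}

For (\ref{eq:sub}), take a product of two ground states with definite particle
numbers. The bonds joining the two sets then have zero expectation. Also,
$E(Y)\leq0$, because a state with one electron per site has zero energy.

For (\ref{eq:cut}), let $S=Z\cap\partial Y$. Apply (\ref{eq:bond}) with
$\theta=1/(4d)$ to every bond that meets $S$, taking $x$ in $S$. These bonds and
the term $UD_S/2$ add up to at least $-8d^2J|S|$. What remains is
$H_Y+H_{Z\setminus(Y\cup S)}$, and
$E(Z\setminus(Y\cup S))\geq E(Z\setminus Y)$ by (\ref{eq:sub}).
\hfill$\blacksquare$

\bigskip

In a region that is not too large, second order perturbation theory is
accurate. Let $P_Y$ project onto $D_Y=0$. Its range is the space of one spin
per site of $Y$.

\begin{lemma}
Let $\theta=U^{-1/2}$. If $U$ is large enough and $J|Y|\leq1$, then
\begin{eqnarray}
H_Y&\geq&-(1+C\theta)JX_YP_Y+\theta U(1-P_Y)\ ,\label{eq:second}\\
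\bigl|E(Y)+J\|X_Y\|\bigr|&\leq&C\theta J|Y|\ .\label{eq:EY}
\end{eqnarray}
\label{lem:second}
\end{lemma}

To prove this, drop the subscript $Y$ and write $\bar P=1-P$. We have $PTP=0$,
the range of $TP$ lies in the space $D=2$, and $PT^2P=4XP$. Since
$J|Y|/\theta\leq\theta U$, summing (\ref{eq:bond}) over the bonds gives
\begin{equation}
\pm\bar PT\bar P\leq3d\,\theta UD\ .
\label{eq:TD}
\end{equation}
Therefore
\[
H-\theta U\bar P\ \geq\ (1-C\theta)\frac U2D+PT\bar P+\bar PTP
\ \geq\ -\frac{PT^2P}{(1-C\theta)U}\ ,
\]
by completing the square. This is (\ref{eq:second}), and it implies the lower
bound on $E(Y)$.

For the upper bound, let $\phi$ be a normalized top eigenvector of $X$ and use
$\phi-U^{-1}T\phi$. By (\ref{eq:TD}), the expectation of $H$ in this vector is
at most $-(1-C\theta)J\|X\|$. Its squared norm is
$1+J\|X\|/U\leq1+C\theta^2$. \hfill$\blacksquare$

\section{MANY-HOLE ENERGIES}
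\label{sec:many}

\subsection{LOWER BOUNDS}

{\it Theorem \ref{theo:many}:} By the particle-hole symmetry we may assume
$n\geq1$.

{\bf Step 1}: Expand $e^{-\beta H_Y}$ in powers of $T_Y$, and insert the joint
eigenprojections of the $q_x$ between all factors. This gives
\[
e^{-\beta H_Y}=\sum_\omega W(\omega)\ .
\]
A history $\omega$ consists of jump times in $(0,\beta)$, an ordered pair of
neighbors $(x,y)$ for each jump, and the values of all $q_x$ between the
jumps. The sum includes the integration over the times, and it converges
absolutely in norm. A jump $(x,y)$ contributes the factor $-v_{xy}$. It lowers
$q_x$ by one and raises $q_y$ by one.

Over each site, draw an upward segment in every time interval in which $q=1$,
and a downward segment in every interval in which $q=-1$. At a jump $(x,y)$,
the value $q_x$ changes from $1$ to $0$ or from $0$ to $-1$. In both cases
exactly one segment arrives at $x$. Likewise, exactly one segment leaves from
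$y$. Joining these two, we obtain disjoint oriented curves, which are closed or
have their ends at the times $0$ and $\beta$.

Call a curve that runs from time $0$ to time $\beta$ a {\it line}, and let
$N(\omega)\leq|Y|$ be the number of lines. Since $Q$ is the net number of
upward crossings of any time level, $Q=n$ implies $N\geq n$. For such $N$, the
inclusion-exclusion formula reads
\[
1=\sum_{m=n}^N(-1)^{m-n}\binom{m-1}{n-1}\binom Nm\ .
\]
Consequently,
\begin{equation}
e^{-\beta E_n(Y)}\leq C_Y\sum_{m=n}^{|Y|}\|G_m(\beta)\|\ ,\qquad
G_m(\beta)=\sum_\omega\binom{N(\omega)}mW(\omega)\ .
\label{eq:Gm}
\end{equation}
The constant $C_Y$ depends on the volume but not on $\beta$. It will disappear
when $\beta\to\infty$.

{\bf Step 2}: Fix $m$ disjoint lines and sum $W(\omega)$ over all histories
that contain them. Between two consecutive jump times of these lines, they
occupy a fixed set $S$ of sites. The values of $q$ on $S$ are prescribed, no
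other jump touches $S$, and there is no further restriction. Such a time
interval, of length $s$, thus contributes the factor
\begin{equation}
\Pi_S\,\exp\bigl[-s\,(U|S|/2+H_{Y\setminus S})\bigr]\ ,
\label{eq:slice}
\end{equation}
where $\Pi_S$ projects onto the prescribed values. The whole sum is the time
ordered product of these factors and of the $-v_{xy}$ that belong to the lines.
By (\ref{eq:sub}), the norm of (\ref{eq:slice}) is at most
$e^{-s(U|S|/2+E(Y))}$. This is how the extensive energy $E(Y)$ is removed
without any error.

A line crosses each time level that is not a jump time an odd number of times.
An {\it excursion} is the part of the line in a maximal time interval in which
this number is at least three. It is a connected piece of the line, because the
levels just before and just after it are crossed only once.

Outside its excursions the line moves upward, and its jumps act as
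$-\Pi_yv_{xy}\Pi_x$, where $\Pi_x$ projects onto $q_x=1$. This operator has
norm 1. Any other jump has norm at most 2. Give a line, or a piece of a line,
the weight
\[
w(\gamma)=2^{k}e^{-U|\gamma|/2}\ ,
\]
where $k$ is the number of jumps in excursions and $|\gamma|$ is the total
length of the segments. If $z(\beta)$ is the total weight of all lines in
$\Lambda$, we have shown that
\begin{equation}
\|G_m(\beta)\|\leq e^{-\beta E(Y)}\,z(\beta)^m/m!\ .
\label{eq:Gz}
\end{equation}

{\bf Step 3}: Let $\nu(u)\,du$ be the total weight of the excursions of
duration $u$ that the line enters at a given site and time. We claim that
\begin{equation}
\int_0^\infty e^{uU/2}\,\nu(u)\,du\ \leq\ \sum_{k\geq2}(4d)^k(6/U)^{k-1}
\ \leq\ C_1J\ .
\label{eq:nu}
\end{equation}
An excursion has $k\geq2$ jumps. List them in the order in which the line
passes through them, and let $r_1,\dots,r_{k-1}\in\mathbb R$ be the successive
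time differences. The earliest jump takes place at the initial time of the
excursion. Hence the $r_i$ determine all jump times, including the duration
$u$, and the change of variables has Jacobian one. There are at most $(2d)^k$
sequences of sites. Finally $|\gamma|\geq3u$, so that
\[
e^{uU/2}e^{-U|\gamma|/2}\leq e^{-U|\gamma|/3}\leq\prod_ie^{-U|r_i|/3}\ .
\]
Integration over the $r_i$ proves (\ref{eq:nu}).

The upward pieces of duration $s$ that start at a given site have total weight
$e^{-s(U/2-2d)}=e^{-s\mu_0}$. A line is an alternating sequence of upward
pieces and excursions. For $0<\mu<\mu_0-C_1J$ this gives
\begin{equation}
\int_0^\infty e^{\beta\mu}z(\beta)\,d\beta\ \leq\
|\Lambda|\sum_{j\geq0}\frac{(C_1J)^j}{(\mu_0-\mu)^{j+1}}\ <\ \infty\ .
\label{eq:laplace}
\end{equation}
Thus $z(\beta)\leq e^{-\beta\mu}$ along some sequence $\beta\to\infty$. By
(\ref{eq:Gm}) and (\ref{eq:Gz}), $E_n(Y)\geq E(Y)+n\mu$. \hfill$\blacksquare$

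\bigskip

From now on we use that $E(\Lambda)=E_0$. The estimate just given ignores the
effect of the hole on the spins. For one hole we can keep this effect by
summing the upward pieces exactly. On
$\widehat{\mathcal H}=\bigoplus_{x\in\Lambda}{\rm Ran}\,\Pi_x$ define the
self-adjoint matrix $\widehat H$ by
\begin{equation}
\widehat H_{xx}=U/2+H_{\Lambda\setminus\{x\}}\ ,\qquad
\widehat H_{yx}=\Pi_yv_{xy}\Pi_x\quad\text{for neighbors }x,y\ ,
\end{equation}
with all other entries zero. This is the Hamiltonian of a {\it marked} hole,
which can only change places with a single electron. Its position is well
defined, whatever happens on the other sites.

\begin{lemma}
Let $\lambda=\min\{\inf{\rm spec}\,\widehat H,\ E_0+U/2\}$. If $U$ is large
enough, then $E_1\geq\lambda-C_1J$.
\label{lem:marked}
\end{lemma}

For the proof, take $Y=\Lambda$ and write $G_1=\sum_{x,y}G_{yx}$, where
$G_{yx}$ collects the lines from $x$ to $y$. We regard $G=(G_{yx})$ as an
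operator on $\widehat{\mathcal H}$, so that $\|G_1\|\leq|\Lambda|\,\|G\|$.

In the product found in Step 2, the upward pieces of duration $s$ sum to
$e^{-s\widehat H}$. The excursions of duration $u$ sum to a matrix $\Sigma(u)$.
The norms of its entries are bounded by a translation invariant kernel whose
row sums equal $e^{-uE_0}\nu(u)$. By Schur's test,
$\|\Sigma(u)\|\leq e^{-uE_0}\nu(u)$. Moreover,
\[
G(\beta)=\sum_{j\geq0}\int e^{-s_j\widehat H}\,\Sigma(u_j)\,
e^{-s_{j-1}\widehat H}\cdots\Sigma(u_1)\,e^{-s_0\widehat H}\ ,
\]
where the integral is over positive $s_i$ and $u_i$ with sum $\beta$. If
$E<\lambda-C_1J$, then (\ref{eq:nu}) shows that
\[
\int_0^\infty e^{\beta E}\|G(\beta)\|\,d\beta\ \leq\
\sum_{j\geq0}\frac{(C_1J)^j}{(\lambda-E)^{j+1}}\ <\ \infty\ .
\]
Add to this (\ref{eq:laplace}) with $\mu=U/4$. We obtain a sequence
$\beta\to\infty$ along which both $\|G\|\leq e^{-\beta E}$ and
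$z\leq e^{-\beta U/4}$. By (\ref{eq:Gz}), the terms with $m\geq2$ in
(\ref{eq:Gm}) are then at most $e^{-\beta(E_0+U/2)}\leq e^{-\beta E}$. Hence
$E_1\geq E$. \hfill$\blacksquare$

\subsection{UPPER BOUNDS AND BINDING}

Here and in the next section, a {\it cell} is a cube of side
$\ell=\lceil R^{3/4}\rceil$ belonging to a fixed paving of $\mathbb Z^d$. The
sets that we build from cells have diameter of order $R$, and we view them as
subsets of $\Lambda$.

\bigskip

{\it Theorem \ref{theo:pair}:} Let $r$ be the minimizing radius in
(\ref{eq:kappa}), and let $Y$ be the union of the cells that meet
$\Omega_{rR}$. Then
\[
aJ|Y|=(|\Omega_r|+o(1))\,\varepsilon\ ,\qquad|\partial Y|\leq2d|Y|/\ell\ ,
\qquad\|X_Y\|\leq(a+d/\ell)|Y|\ ,
\]
the last by (\ref{eq:a}). From (\ref{eq:cut}) and (\ref{eq:EY}),
\begin{equation}
E(\Lambda\setminus Y)\leq E_0-E(Y)+CJ|\partial Y|
\leq E_0+(|\Omega_r|+o(1))\,\varepsilon\ .
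\label{eq:outside}
\end{equation}

Outside $Y$ we use a ground state of $H_{\Lambda\setminus Y}$, which has $Q=0$
by Theorem \ref{theo:many}. In $Y$ we put $|Y|-n$ electrons, all with spin up.
They are free fermions, and $D_Y=n$. The hopping matrix of $Y$ has a spectrum
that is symmetric about zero. Their lowest energy is therefore
$n\mu_0+\sum_{j\leq n}\lambda_j(Y)$, where the $\lambda_j(Y)$ are the
eigenvalues of the lattice Laplacian on $Y$ with Dirichlet conditions.

The min-max principle, with trial functions $f(x/R)$ and
$f\in C_c^\infty(\Omega_r)$, gives
$\lambda_j(Y)\leq(\lambda_j(\Omega_r)+o(1))\,\varepsilon$. The bonds that leave
$Y$ have zero expectation in the product state. Adding (\ref{eq:outside})
proves (\ref{eq:upper}).

It remains to deduce (\ref{eq:pair}) from Theorem \ref{theo:one}, whose proof
follows below. Together with (\ref{eq:upper}), that theorem gives
$\Delta_{\rm pair}\geq(2\kappa_1-\kappa_2-o(1))\,\varepsilon$. By scaling,
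\[
\kappa_2=\kappa_1\,(1+\lambda_2/\lambda_1)^{d/(d+2)}\ .
\]
For the disk, $\lambda_2/\lambda_1=(3.8317\ldots/2.4048\ldots)^2<2.539$, whence
$2\kappa_1-\kappa_2>1.01$. For the ball in three dimensions,
$\lambda_2/\lambda_1=(4.4934\ldots/\pi)^2<2.046$, whence
$2\kappa_1-\kappa_2>0.67$. \hfill$\blacksquare$

\section{THE ENERGY OF ONE HOLE}
\label{sec:one}

{\it Theorem \ref{theo:one}:} The upper bound is (\ref{eq:upper}) with $n=1$.
Since $J=o(\varepsilon)$, Lemma \ref{lem:marked} reduces the lower bound to
\begin{equation}
\widehat H\geq E_0+\mu_0+(\kappa_1-o(1))\,\varepsilon\ .
\label{eq:goal}
\end{equation}
We fix a large number $M$ and a small number $\eta>0$. The errors written
$o(\varepsilon)$ may depend on them. At the end we let $M\to\infty$ and
$\eta\to0$.

{\bf Step 1}: We confine the hole and discard the distant background. Let $B$
be a cube made of cells, with side between $MR$ and $2MR$. Choose a real
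function $\chi$ supported in $B$ with $\sum_x\chi(x)^2=1$ and
\[
\sum_x|\chi(x+e)-\chi(x)|^2\leq C(MR)^{-2}
\]
for every unit vector $e$. A product of sine functions will do. Let $\chi_z$
multiply the $x$-component of a vector in $\widehat{\mathcal H}$ by
$\chi(x-z)$. The matrix $\sum_z\chi_z\widehat H\chi_z-\widehat H$ has only
nearest neighbor entries, each of norm at most $C(MR)^{-2}$. At the price of
$C\varepsilon/M^2$ we may thus assume that the marked hole is in $B$.

Let $h\in B$ be its position and let $\theta=U^{-1/2}$. Note that $J|B|$ is of
order $\varepsilon$. By (\ref{eq:sub}), (\ref{eq:EY}) and (\ref{eq:a}),
\[
E(\Lambda\setminus B)\geq E_0-E(B)\geq E_0+aJ|B|-o(\varepsilon)\ .
\]
Combining this with (\ref{eq:cut}) and (\ref{eq:second}), we get
\begin{equation}
H_{\Lambda\setminus\{h\}}\geq E_0+aJ|B|-JX_{B\setminus\{h\}}P_{B\setminus\{h\}}
+\theta U(1-P_{B\setminus\{h\}})-o(\varepsilon)\ .
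\label{eq:box}
\end{equation}
The hopping of the marked hole within $B$ has norm at most $2d$, and it
commutes with $P=\bigoplus_hP_{B\setminus\{h\}}$. On the range of $1-P$, the
term $\theta U$ gives much more than (\ref{eq:goal}). The sites outside $B$ now
play no role, and we omit them.

On the range of $P$, a state is a family $\Psi=(\psi_h)_{h\in B}$, where
$\psi_h$ is a state of the spins on $B\setminus\{h\}$. We use Nagaoka's basis
\cite{N,T},
\[
(-1)^h\,c_{h\uparrow}\prod_{x\in B}c^*_{x\sigma_x}|0\rangle\ ,\qquad
\sigma_h=\,\uparrow\ ,
\]
with a fixed order of the factors. In this basis $\widehat H_{yh}=-\tau_{yh}$,
where the unitary $\tau_{yh}$ moves the spin at $y$ to $h$. The hopping term is
therefore $-2d+\mathcal T$, where $\mathcal T$ is the quadratic form
\begin{equation}
\mathcal T(\Psi)=\sum_{\langle hy\rangle}\|\psi_y-\tau_{yh}\psi_h\|^2\ .
\label{eq:T}
\end{equation}
Here $\psi_y=0$ for $y\notin B$, and a bond from $h\in B$ to such a site
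contributes $\|\psi_h\|^2$. By (\ref{eq:box}), it suffices to prove that
\begin{equation}
\mathcal T+J\bigl(a|B|-X_{B\setminus\{h\}}\bigr)\ \geq\
(1-C\eta)\,\kappa_1\varepsilon-o(\varepsilon)\ .
\label{eq:goal2}
\end{equation}

{\bf Step 2}: We express the exchange energy by one number for each cell. If a
cell $K$ contains $n_K$ spins with total spin $S_K$, put
\[
m_K=n_K/2-S_K\ .
\]
Here $n_K=\ell^d$ or $\ell^d-1$, depending on the position of the hole. The
operators $m_K$ have nonnegative integer eigenvalues and commute with each
other. A cell with $m_K=0$ is fully ferromagnetic.

The operator $X_{K\setminus\{h\}}$ commutes with the total spin vector of $K$.
A highest weight vector has $m_K$ down spins, and $s_{xy}$ is at most the
number of down spins on the bond. Hence $X_{K\setminus\{h\}}\leq2d\,m_K$. Also,
$X_{K\setminus\{h\}}\leq a\ell^d$ by (\ref{eq:a}). At most $d|B|/\ell$ bonds
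join different cells, and so
\begin{equation}
J\bigl(a|B|-X_{B\setminus\{h\}}\bigr)\geq
J\sum_{K\subset B}\bigl(a\ell^d-2d\,m_K\bigr)_+-o(\varepsilon)\ .
\label{eq:exchange}
\end{equation}

{\bf Step 3}: The kinetic energy pulls in the opposite direction. The next
lemma is a Poincar\'e inequality, and it may be read as a quantitative form of
Nagaoka's theorem. Let $\mathcal T_K$ be the part of (\ref{eq:T}) that comes
from the bonds inside $K$.

\begin{lemma}
For every cell $K\subset B$,
\begin{equation}
\sum_{h\in K}\langle\psi_h,m_K\psi_h\rangle\leq C\ell^{d+2}\,\mathcal T_K(\Psi)\ .
\label{eq:poincare}
\end{equation}
\label{lem:poincare}
\end{lemma}

The proof compares permutations with moves of the hole, in the manner of
\cite{DS}. Let $\pi_{xy}$ interchange the spins at $x$ and $y$, with
$\pi_{xx}=1$, and put $\delta_h(x,y)=\|(1-\pi_{xy})\psi_h\|$. If $x,y,z$ are
distinct, then $\pi_{xy}=\pi_{xz}\pi_{zy}\pi_{xz}$. Hence, for all $x,y,z$,
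\begin{equation}
\delta_h(x,y)\leq2\delta_h(x,z)+\delta_h(z,y)\ .
\label{eq:triangle}
\end{equation}
Let $g(z)^2$ be the sum of the terms of $\mathcal T_K$ whose bonds lie within
distance 2 of $z$. Then $\sum_{z\in K}g(z)^2\leq C\mathcal T_K$.

First let $z,z'\in K$ be neighbors of $h$ in perpendicular directions. Moving
the hole once around the square that contains $h,z,z'$ applies a cyclic
permutation $c$ to the three spins on that square. Summing the four differences
in (\ref{eq:T}) along the way gives $\|(1-c)\psi_h\|\leq Cg(h)$. Three spins
$1/2$ have no antisymmetric state, which means that
$(1-\pi_{zz'})(1+c+c^2)=0$. Therefore
\begin{equation}
\delta_h(z,z')=\bigl\|(1-\pi_{zz'})\bigl(1-\tfrac13(1+c+c^2)\bigr)\psi_h\bigr\|
\leq Cg(h)\ .
\label{eq:local}
\end{equation}
By (\ref{eq:triangle}), the bound $\delta_h(z,z')\leq Cg(h)$ also holds for
opposite neighbors, since $h$ has a neighbor in $K$ perpendicular to both.

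Next, for $y\in K\setminus\{h\}$, let $h=z_0,z_1,\dots,z_k=y$ be the shortest
path that adjusts the coordinates one after the other. Put
\[
V_j=\tau_{z_jz_{j-1}}\cdots\tau_{z_1z_0}\ ,\qquad
\phi_j=V_j^{-1}\psi_{z_j}\ ,\qquad\phi_0=\psi_h\ .
\]
Then $\|\phi_{j+1}-\phi_j\|\leq g(z_j)$. The unitary $V_j$ moves the spin at
$z_i$ to $z_{i-1}$ for $1\leq i\leq j$. Hence, for $1\leq j<k$, it carries
$\pi_j:=\pi_{z_jz_{j+1}}$ into the interchange of the two neighbors
$z_{j-1},z_{j+1}$ of $z_j$. By (\ref{eq:local}),
\[
\|(1-\pi_j)\phi_j\|\leq Cg(z_j)\ .
\]
Now $\pi_{z_1y}=\pi_1\pi_2\cdots\pi_{k-1}\cdots\pi_2\pi_1$. Apply these factors
to $\phi_0$ one at a time. Just before $\pi_j$ acts, replace the current vector
by $\phi_j$. Then replace $\pi_j\phi_j$ by $\phi_j$, and at the end return to
$\phi_0$. All factors are unitary, so the errors add, and
$\delta_h(z_1,y)\leq C\sum_jg(z_j)$.

Fix one neighbor $z(h)\in K$ of each $h$. By (\ref{eq:triangle}),
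(\ref{eq:local}) and Schwarz's inequality,
\[
\delta_h(z(h),y)^2\leq C\ell\sum_{j=0}^kg(z_j)^2\ .
\]
Each site lies on the path of at most $d\ell^{d+1}$ pairs $(h,y)$. One more use
of (\ref{eq:triangle}) gives
\begin{equation}
\sum_{h\in K}\ \sum_{x,y\in K\setminus\{h\}}\delta_h(x,y)^2
\leq C\ell^d\sum_{h,y}\delta_h(z(h),y)^2\leq C\ell^{2d+2}\,\mathcal T_K\ .
\label{eq:allpairs}
\end{equation}
Finally, $\delta_h(x,y)^2=4\langle\psi_h,s_{xy}\psi_h\rangle$ for $x\neq y$.
The sum of $s_{xy}$ over all pairs of spins in $K$ equals
\[
\tfrac12\bigl[\tfrac{n_K}2\bigl(\tfrac{n_K}2+1\bigr)-S_K(S_K+1)\bigr]
\ \geq\ \tfrac14\,n_Km_K\ .
\]
Thus (\ref{eq:allpairs}) implies (\ref{eq:poincare}). \hfill$\blacksquare$

\bigskip

{\bf Step 4}: We now freeze the shape of the bubble. This costs little, because
one move of the hole changes $m_K$ by at most one.

Let $\varphi(m)$ be $0$ for $m\leq\eta\ell^d$, $\pi/2$ for $m\geq2\eta\ell^d$,
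and linear in between. For each union $\mathcal G\subset B$ of cells, put
\[
F_{\mathcal G}=\prod_{K\subset\mathcal G}\cos\varphi(m_K)
\prod_{K\subset B\setminus\mathcal G}\sin\varphi(m_K)\ .
\]
Then $\sum_{\mathcal G}F_{\mathcal G}^2=1$, and the $F_{\mathcal G}$ commute
with the right side of (\ref{eq:exchange}).

A move inside a cell commutes with all the $m_K$. Consider a move from $h\in K$
to $y\in K'\neq K$. It adds one spin to $K$ and takes one from $K'$. By the
rule for adding a spin $1/2$, we have
$\tau_{yh}=\sum_{i,j\in\{0,1\}}\tau^{ij}$, where $\tau^{ij}$ raises $m_K$ by
$i$, lowers $m_{K'}$ by $j$, and leaves the other cells unchanged. Each
$\tau^{ij}$ is a Fourier coefficient of the family of unitaries obtained by
conjugating $\tau_{yh}$ with $\exp[{\rm i}(sm_K+s'm_{K'})]$, so it has norm at
most 1. Summing over $\mathcal G$, we find
\[
\sum_{\mathcal G}F_{\mathcal G}\tau^{ij}F_{\mathcal G}=\tau^{ij}
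\cos\bigl[\varphi(m_K+i)-\varphi(m_K)\bigr]
\cos\bigl[\varphi(m_{K'}-j)-\varphi(m_{K'})\bigr]\ .
\]
The product of the cosines differs from 1 by at most $C(\eta\ell^d)^{-2}$.
Since $\ell^{2d}\geq R^3$, it follows that
\begin{equation}
\mathcal T(\Psi)\geq\sum_{\mathcal G}\mathcal T(F_{\mathcal G}\Psi)
-o(\varepsilon)\|\Psi\|^2\ .
\label{eq:ims}
\end{equation}

Let $\Phi=(\phi_h)$ be a normalized vector in the range of $F_{\mathcal G}$. On
this range, $m_K\leq2\eta\ell^d$ for the cells in $\mathcal G$, and
$m_K\geq\eta\ell^d$ for the other cells. The sum in (\ref{eq:exchange}),
including its factor $J$, is then at least
\[
(a-4d\eta)J|\mathcal G|\geq(1-C\eta)\,\varepsilon\,|\mathcal G|/R^d\ ,
\]
where $|\mathcal G|$ is the number of sites in $\mathcal G$. In view of
(\ref{eq:ims}), inequality (\ref{eq:goal2}) will follow from
\begin{equation}
R^2\,\mathcal T(\Phi)+|\mathcal G|/R^d\geq\kappa_1-o(1)\ ,
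\label{eq:goal3}
\end{equation}
uniformly in $\mathcal G$ and $\Phi$.

{\bf Step 5}: Put $f(h)=\|\phi_h\|$, extended by zero outside $B$. The triangle
inequality and Lemma \ref{lem:poincare} give
\begin{equation}
\sum_{\langle hy\rangle}|f(h)-f(y)|^2\leq\mathcal T(\Phi)\ ,\qquad
\sum_{h\notin\mathcal G}f(h)^2\leq C\eta^{-1}\ell^2\,\mathcal T(\Phi)\ .
\label{eq:scalar}
\end{equation}
The spins have now disappeared from the problem.

Suppose that (\ref{eq:goal3}) fails. Then there is a sequence with $R\to\infty$
along which its left side converges to a number less than $\kappa_1$. Let
$u(x)=R^{d/2}f(\lfloor Rx\rfloor)$, so that $\|u\|_2=1$. Let $\tilde u$ be the
function that agrees with $u$ on $R^{-1}\mathbb Z^d$ and is affine in each
variable on every elementary cube. By convexity and (\ref{eq:scalar}),
\[
\int|\nabla\tilde u|^2\leq R^2\,\mathcal T(\Phi)\ ,\qquad
\|\tilde u-u\|_2^2\leq C\,\mathcal T(\Phi)\to0\ .
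\]
After a translation, all these functions are supported in one bounded set. By
Rellich's theorem, a subsequence of the $u$ converges in $L^2$ to some
$v\in H^1(\mathbb R^d)$ with
\[
\|v\|_2=1\ ,\qquad\int|\nabla v|^2\leq\liminf R^2\,\mathcal T(\Phi)\ .
\]

Since $\ell/R\to0$, the second inequality in (\ref{eq:scalar}) shows that the
limit is unchanged if $f$ is replaced by its restriction to $\mathcal G$. We
pass to a subsequence on which these restricted functions converge almost
everywhere. Fatou's lemma then gives
\[
|\{v\neq0\}|\leq\liminf|\mathcal G|/R^d\ .
\]
Choose $r$ with $|\Omega_r|=|\{v\neq0\}|$. The Faber--Krahn inequality states
that $\int|\nabla v|^2\geq\lambda_1(\Omega_r)\|v\|_2^2$. The limit of the left
side of (\ref{eq:goal3}) is therefore at least
$\lambda_1(\Omega_r)+|\Omega_r|\geq\kappa_1$, a contradiction.

This proves (\ref{eq:goal3}), and hence (\ref{eq:goal2}). Together with Step 1
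it yields
\[
\widehat H\geq E_0+\mu_0+(\kappa_1-C\eta-CM^{-2}-o(1))\,\varepsilon\ .
\]
As $\eta$ and $M$ are arbitrary, (\ref{eq:goal}) follows. \hfill$\blacksquare$

\end{document}
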